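\documentclass[10pt,a4paper]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,mathtools,enumitem}
\usepackage[colorlinks=true,linkcolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exmp}[thm]{Example}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\OO}{\mathscr{O}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\hvol}{\widehat{\mathrm{vol}}}
\newcommand{\ddb}{\sqrt{-1}\,\partial\bar{\partial}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\spl}{sp}

\title[The Cheeger--Colding stratification of K\"ahler--Einstein limits]{Algebraicity of the Cheeger--Colding stratification of K\"ahler--Einstein limits}
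\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Donaldson and Sun proved that a compact non-collapsed Gromov--Hausdorff limit of polarized K\"ahler--Einstein manifolds is a projective variety whose metric singular set is its algebraic singular locus. We prove that its entire Cheeger--Colding stratification is algebraic: the stratum $\cS^{2k}$ is a constructible set of complex dimension at most $k$. Each stratum satisfies the sharp Minkowski estimate, and its Hausdorff measure is given by an intersection number. The strata need not be locally closed. The main step is a splitting theorem for arbitrary klt singularities: each Zariski tangent direction to the locus of constant local volume splits a line off the K-semistable degeneration.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The singularities of a non-collapsed Gromov--Hausdorff limit $Z$ of manifolds with Ricci curvature bounded below are organized by the symmetries of their tangent cones. Cheeger and Colding \cite{CC97} introduced the strata
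\[
\cS^j \coloneqq \{x \in Z : \text{no tangent cone at $x$ splits off $\RR^{j+1}$}\},
\]
and showed that $\cS^j$ has Hausdorff dimension at most $j$.

The strongest general result on these sets is due to Cheeger, Jiang and Naber \cite{CJN21}, following \cite{CN13}. The stratum $\cS^j$ is $j$-rectifiable, and it is an increasing union of quantitative strata $\cS^j_{\epsilon}$, each of locally finite $j$-dimensional measure. A lower Ricci bound gives little more, since Cantor sets occur as strata \cite{LN20,CJN21}. Limits of Einstein manifolds are expected to be much more regular; see \cite{Nab20} for a survey of such questions. Their singular set has codimension at least four \cite{CCT02,CN15} and locally finite measure in that codimension \cite{JN21}. For the lower strata, the basic questions remain: does $\cS^j$ have finite $j$-dimensional measure, and is it a finite union of manifolds?

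In the K\"ahler setting, one can ask whether the strata are algebraic. Let $Z$ be a limit of polarized K\"ahler--Einstein manifolds $(M_i,L_i,\omega_i)$ of complex dimension $n$ and diameter at most $D$. We call it a \emph{K\"ahler--Einstein limit of type $(n,D)$}; see Definition \ref{def:limit}. This includes all limits of K\"ahler--Einstein Fano manifolds. By \cite{DS14}, $Z$ is a projective klt variety with a limit polarization $L$, and the metric singular set is its singular locus. Liu and Sz\'ekelyhidi \cite{LS22} showed that under a lower Ricci bound alone, the singular set is a countable union of subvarieties. These results concern the union of all the singular strata. At a single point of $Z$, the tangent cone is unique \cite{DS17} and is determined by the algebraic germ \cite{LX18,LWX21}.

We answer the questions above for all strata of all K\"ahler--Einstein limits in this sense. Our methods do not apply to general Einstein limits.

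\begin{thm}[Theorems \ref{thm:algebraic}, \ref{thm:minkowski} and \ref{thm:measure}] \label{main1}
Let $Z$ be a K\"ahler--Einstein limit of type $(n,D)$, and $0 \leq k \leq n$. Then the following hold:
\begin{enumerate}[label=\emph{(\arabic*)},nosep]
\item $\cS^{2k} = \cS^{2k+1}$ is a Zariski constructible subset of $Z$ of dimension at most $k$. In particular, it is a finite union of complex manifolds, and $\cS^0$ is finite.
\item There is a constant $C = C(n,D)$ such that the $r$-neighborhood of $\cS^{2k}$ satisfies
\[
\Vol B_r(\cS^{2k}) \leq C r^{2n-2k} \quad \text{for all } 0 < r \leq 1.
\]
\item If $V_1,\ldots,V_m$ are the $k$-dimensional components of the closure of $\cS^{2k}$, then
\[
\cH^{2k}(\cS^{2k}) = \frac{(2\pi)^k}{k!} \sum_{i=1}^m (L^k \cdot V_i).
\]
\end{enumerate}
\end{thm}

The link with algebraic geometry is the local volume $\hvol(x,X)$ of a klt singularity, introduced in \cite{Li18}. On $Z$ it equals $n^n$ times the volume density. We show that the level sets of the local volume force splittings on every klt variety, even at points where the level sets are singular.

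\begin{thm}[Theorem \ref{thm:splitting}] \label{main2}
Let $X$ be a klt variety, $x \in X$ be a closed point, and
\[
S = \{y \in X : \hvol(y,X) = \hvol(x,X)\}
\]
with its reduced structure. If the Zariski tangent space $T_xS$ has dimension $e$, then the K-semistable degeneration of $x \in X$ is a product $\mathbb{A}^e \times X'$.
\end{thm}

This is an analogue of the relation between the Hilbert--Samuel stratum and the directrix of the tangent cone in resolution of singularities; see \cite{Hir64,Gir74}.

Constructibility in Theorem \ref{main1} is the most that one can expect.

\begin{exmp}
There is a K\"ahler--Einstein limit $Z \subset \mathbb{P}^5$ of dimension $4$ that is singular along a line $\ell$, with the following property. The tangent cone at a general point of $\ell$ is the product of $\CC$ with a three-dimensional quadric cone, while at a special point it is $\CC^2 \times (\CC^2/{\pm1})$. So $\cS^2$ is not closed. In particular, it is not contained in any $\cS^2_{\epsilon}$, and the estimates of \cite{CJN21} do not bound its measure. In dimension $6$ there are strata that are not locally closed. See Section \ref{sec:example}.
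\end{exmp}

\subsection*{Outline of the proof}
The number of flat factors of the tangent cone at $x$ is the dimension of the degree one part of the graded algebra $G$ of the minimizing valuation. By a theorem of Z.~Chen \cite{Che24}, the ideals of the minimizing valuations form flat families when the local volume is constant. Applied along the diagonal of $Z \times Z$, this gives constructibility.

For Theorem \ref{main2}, we consider the scheme $H$ of truncated ideal sequences on $X$. A non-zero tangent vector of $H$ at the minimizing sequence has a leading term, which is a derivation of $G$ of negative degree. By the uniqueness of the minimizer, such a derivation must be a translation along a flat factor. Hence $H$ is formally embedded in $X$, and its tangent directions give flat factors. Chen's theorem shows that its image contains the germ of $S$.

For the measure estimates, we compare the Hausdorff measure on a subvariety $V$ with the Monge--Amp\`ere measure of the K\"ahler current on $V$. Lelong's inequality, applied at all scales, gives Theorem \ref{main1}(2). At a general point of a $k$-dimensional component of $\cS^{2k}$, the functions of degree one are coordinates on $V$. So the rescalings of $V$ converge with multiplicity one to the flat factor, which gives Theorem \ref{main1}(3).

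\section{Preliminaries}

We work over $\CC$. A \emph{klt variety} is a normal variety $X$ such that $K_X$ is $\mathbb{Q}$-Cartier and $(X,0)$ is klt. Points are closed unless we say otherwise.

\subsection{Local volumes}

Let $x \in X = \Spec R$ be a klt singularity of dimension $n$. For a real valuation $v$ centered at $x$, we write $A(v)$ for its log discrepancy, and
\[
\fa_{\lambda}(v) = \{f \in R : v(f) \geq \lambda\}, \qquad \mathrm{vol}(v) = \lim_{\lambda \to \infty} \frac{\dim R/\fa_{\lambda}(v)}{\lambda^n/n!}.
\]
The \emph{local volume} $\hvol(x,X)$ is the infimum of $A(v)^n \mathrm{vol}(v)$ over all such $v$ with $A(v) < \infty$.

\begin{thm}[{\cite{Blu18,LX18,Xu20,XZ21,XZ25}}] \label{thm:sdc}
There is a unique minimizer $v_x$ with $A(v_x) = n$, and it is quasi-monomial. The algebra
\[
G_x = \bigoplus_{\lambda \geq 0} G_{x,\lambda}, \qquad G_{x,\lambda} = \fa_{\lambda}(v_x)/\fa_{>\lambda}(v_x),
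\]
is finitely generated, and $\Spec G_x$ is a K-semistable Fano cone. The valuation $\mathrm{wt}$ defined by the grading is the minimizer at its vertex, and $A(\mathrm{wt}) = n$. Conversely, a quasi-monomial valuation whose graded algebra defines a K-semistable Fano cone is a minimizer.
\end{thm}

We call $\Spec G_x$ the \emph{K-semistable degeneration} of $x \in X$. By the Izumi inequality of \cite{Li18}, every power of $\mathfrak{m}_x$ contains $\fa_{\lambda}(v_x)$ for $\lambda \gg 0$.

By a \emph{family of klt varieties} we mean a flat morphism $\mathcal{X} \to T$ of finite type, with $T$ normal and of finite type over $\CC$, such that $K_{\mathcal{X}/T}$ is $\mathbb{Q}$-Cartier and the fibers are klt.

\begin{thm} \label{thm:family}
Let $\mathcal{X} \to T$ be an affine family of klt varieties, with a section $t \mapsto x_t$.
\begin{enumerate}[label=\emph{(\arabic*)},nosep]
\item \emph{(\cite[Thm.\ 1.3]{Xu20}, \cite{BL21})} The function $t \mapsto \hvol(x_t,\mathcal{X}_t)$ is constructible and lower semi-continuous on the scheme $T$.
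\item \emph{(\cite[Thm.\ 1.1 and \S5.2]{Che24})} Suppose this function is constant. Then there is a decreasing family of ideals $\fb_{\lambda} \subseteq \OO_{\mathcal{X}}$, cosupported on the section for $\lambda > 0$, such that $\fb_{\lambda}\fb_{\mu} \subseteq \fb_{\lambda+\mu}$, each $\OO_{\mathcal{X}}/\fb_{\lambda}$ is finite and flat over $T$, and $\fb_{\lambda}\OO_{\mathcal{X}_t} = \fa_{\lambda}(v_{x_t})$ for all $t$.
\end{enumerate}
\end{thm}

\subsection{K\"ahler--Einstein limits}

A \emph{polarized K\"ahler--Einstein manifold} $(M,L,\omega)$ is a compact K\"ahler manifold with $\mathrm{Ric}(\omega) = c\,\omega$ and $|c| \leq 1$, together with a Hermitian line bundle $L$ of curvature $-\sqrt{-1}\,\omega$. Thus $[\omega] = 2\pi c_1(L)$. If $c = 0$, we require $K_M$ to be trivial.

Let $\mathcal{K}(n,\kappa)$ be the class of such manifolds of dimension $n$ in which every ball of radius $r \leq 1$ has volume at least $\kappa r^{2n}$. It is stable under the rescalings $(M,L,\omega) \mapsto (M,L^a,a\omega)$ for integers $a \geq 1$.

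\begin{defn} \label{def:limit}
A \emph{K\"ahler--Einstein limit of type $(n,D)$} is a Gromov--Hausdorff limit of polarized K\"ahler--Einstein manifolds $(M_i,L_i,\omega_i)$ of dimension $n$ and diameter at most $D$, with a fixed Einstein constant $c \in \{-1,0,1\}$ and $K_{M_i} \simeq L_i^{-c}$.
\end{defn}

We have $\Vol(M_i) \geq (2\pi)^n/n!$. By the Bishop--Gromov inequality, the volumes are bounded above, and $M_i \in \mathcal{K}(n,\kappa)$ for some $\kappa = \kappa(n,D) > 0$. For all the limits that we consider, including the rescaled ones, the convergence of the K\"ahler structures is smooth on the regular locus.

\begin{thm}[{\cite{DS14}}] \label{thm:DS}
A K\"ahler--Einstein limit $Z$ of type $(n,D)$ is a projective klt variety, whose smooth locus is the metric regular set. It carries an ample $\mathbb{Q}$-line bundle $L$, and the limit K\"ahler form extends to a positive current $\omega \in 2\pi c_1(L)$ with continuous local potentials. A multiple of $L$ embeds $Z$ in a projective space. The multiple, the dimension of this space, and the degree of $Z$ are bounded in terms of $(n,D)$.
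\end{thm}

\begin{thm}[{\cite[\S2]{DS17}}] \label{thm:charts}
Suppose $(M_i,L_i,\omega_i) \in \mathcal{K}(n,\kappa)$, and $(M_i,p_i)$ converges to a pointed space $(Y,p)$. After passing to a subsequence, there are constants $\rho, C > 0$ and $m, N \in \mathbb{N}$, and holomorphic sections $s_{i,0},\ldots,s_{i,N}$ of $L_i^m$, such that
\[
|s_{i,j}| + |\nabla s_{i,j}| \leq C \quad \text{and} \quad |s_{i,0}| \geq C^{-1} \quad \text{on } B(p_i,\rho),
\]
and the maps $(s_{i,j}/s_{i,0})_{j=1}^N$ converge uniformly to an injective map $B(p,\rho) \to \CC^N$.
\end{thm}

We use the pluripotential theory of \cite{BT82,Dem85}. On a normal space, a continuous function that is plurisubharmonic on the smooth locus is plurisubharmonic, and so is its restriction to every subvariety. In particular, two continuous potentials for $\omega$ on the smooth locus differ by a function that is pluriharmonic on every complex submanifold.

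For an irreducible closed subvariety $V \subseteq Z$ of dimension $d$, let $\mu_V$ be the Bedford--Taylor measure $(\omega|_V)^d/d!$, defined on a resolution of $V$ and pushed forward. It has no mass on proper subvarieties of $V$, and
\begin{equation} \label{eq:mass}
\mu_V(V) = \frac{(2\pi)^d}{d!}(L^d \cdot V).
\end{equation}

\subsection{Tangent cones}

Let $Z$ be a K\"ahler--Einstein limit. We denote the volume of the unit ball in $\RR^s$ by $\beta_s$, and the volume density at $x \in Z$ by $\theta(x) = \lim_{r \to 0} \Vol B(x,r)/(\beta_{2n}r^{2n})$.

\begin{thm} \label{thm:cone}
For every $x \in Z$, the following hold:
\begin{enumerate}[label=\emph{(\arabic*)},nosep]
\item \emph{(\cite{DS17})} The tangent cone $C_x$ is unique. It is a normal affine variety, whose coordinate ring is graded by the degree of homogeneity under dilation.
\item \emph{(\cite{LX18}; see also \cite{HS17})} We have $\hvol(x,Z) = n^n\theta(x)$, and $v_x$ is the metric order of vanishing:
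\[
v_x(f) = \lim_{r \to 0} \frac{\log \sup_{B(x,r)}|f|}{\log r}.
\]
\item \emph{(\cite[\S3]{DS17})} The graded algebras $G_x$ and $\OO(C_x)$ have the same Hilbert function.
\item \emph{(\cite[\S3]{DS17})} Let $P \subset \OO_{Z,x}$ be a finite dimensional subspace with $v_x(f) = \lambda$ for all non-zero $f \in P$, and let $r_j \to 0$. After passing to a subsequence, there are bases of $P$ that converge on the rescaled balls $r_j^{-1}B(x,r_j)$, locally uniformly, to linearly independent homogeneous functions of degree $\lambda$ on $C_x$.
\end{enumerate}
\end{thm}

The bases in (4) are the adapted bases of \cite{DS17}. They are constructed there for a geometric sequence of scales, and the statement above follows by rounding $r_j$ up to that sequence.

\begin{lem} \label{lem:flat}
Let $\spl(x) \coloneqq \dim G_{x,1}$. There is an isometry $C_x \simeq \CC^{\spl(x)} \times C'$, where $C'$ does not split off a line, and the projection to $\CC^{\spl(x)}$ is given by a basis of the holomorphic functions of degree one. Hence
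\[
\cS^{2k} = \cS^{2k+1} = \{x \in Z : \spl(x) \leq k\}.
\]
\end{lem}

\begin{proof}
This is well known; cf.\ \cite{CCT02}. Write $C_x = \RR^m \times C'$ with $m$ maximal. The link of $C_x$ is an $\mathrm{RCD}^{*}(2n-2,2n-1)$ space by \cite{Ket15a}. By the Obata theorem of \cite{Ket15b}, the homogeneous harmonic functions of degree one on $C_x$ are exactly the linear functions on $\RR^m$. A holomorphic function is harmonic, since it is locally Lipschitz and the singular set has zero capacity. Thus $f \mapsto \mathrm{Re}\,f$ is an injection from $\OO(C_x)_1$ to $(\RR^m)^{*}$.

Conversely, let $u \in (\RR^m)^{*}$. On the regular locus, $\nabla u$ is parallel and $\nabla(r\partial_r) = \mathrm{id}$. So the function $u' = \langle J\nabla u, r\partial_r \rangle$ has gradient $J\nabla u$. Then $u + \sqrt{-1}\,u'$ is holomorphic of degree one, and it extends to $C_x$ by normality. Hence the injection is bijective, and $J$ induces an orthogonal complex structure on $\RR^m$. We conclude by Theorem \ref{thm:cone}(3).
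\end{proof}

\begin{lem} \label{lem:spine}
Let $r_j \to 0$. Suppose $y_j \in Z$ satisfy $\theta(y_j) = \theta(x)$, and converge to $y \in C_x$ under the convergence $(r_j^{-1}Z,x) \to C_x$. Then $y \in \CC^{\spl(x)} \times \{o\}$, where $o$ is the vertex of $C'$.
\end{lem}

\begin{proof}
By the Bishop--Gromov inequality and volume convergence, the ratio $\Vol B(y,s)/(\beta_{2n}s^{2n})$ is at most $\theta(x)$ for all $s > 0$. It is also non-increasing, with limit $\theta(x)$ as $s \to \infty$. So it is constant, and $C_x$ is a metric cone with vertex $y$ by \cite{CC96}. A cone with two distinct vertices splits off the line through them (see \cite{CN13}). Hence $y$ lies on the flat factor.
\end{proof}

\section{Deformations of the minimizing ideal sequence}

In this section, $x \in X = \Spec R$ is a klt singularity of dimension $n$. We write $v = v_x$, $\fa_{\lambda} = \fa_{\lambda}(v)$, and $G = G_x$.

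\subsection{Derivations of negative degree}

Let $\Der(G)_{\lambda}$ denote the space of derivations of $G$ that are homogeneous of degree $\lambda \in \RR$.

\begin{lem} \label{lem:der}
The following hold:
\begin{enumerate}[label=\emph{(\arabic*)},nosep]
\item $\Der(G)_{-b} = 0$ for all $b > 0$ with $b \neq 1$.
\item The restriction map $\Der(G)_{-1} \to \mathrm{Hom}(G_1,G_0) = G_1^{*}$ is injective.
\item If $\dim \Der(G)_{-1} \geq e$, then $G = G'[w_1,\ldots,w_e]$ is a polynomial ring over a graded subalgebra $G'$, with all $w_i \in G_1$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $0 \neq \delta \in \Der(G)_{-b}$ with $b > 0$. Then $\delta$ is locally nilpotent, so $\exp(\delta)$ is an automorphism of $G$.

Suppose $\delta(G_b) = 0$. Then $\exp(\delta)$ fixes the vertex, so $\mathrm{wt} \circ \exp(\delta)$ is a minimizer with log discrepancy $n$. By uniqueness, it equals $\mathrm{wt}$. But if $f$ is homogeneous and $\delta f \neq 0$, then $\mathrm{wt}(\exp(\delta)f) < \mathrm{wt}(f)$. This is a contradiction. Hence there is $w \in G_b$ with $\delta w = 1$, which proves (2).

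By the slice theorem for locally nilpotent derivations, $G = G'[w]$, where $G' = \ker \delta$ is graded. For $s > 0$, let $\mathrm{wt}_s$ be the valuation defined by the given grading on $G'$ and $\deg w = s$. Thus $\mathrm{wt}_b = \mathrm{wt}$. Since $\Spec G = \Spec G' \times \mathbb{A}^1$, we have
\[
A(\mathrm{wt}_s) = n - b + s, \qquad \mathrm{vol}(\mathrm{wt}_s) = \frac{b}{s}\,\mathrm{vol}(\mathrm{wt}).
\]
So $(n-b+s)^n/s$ attains its minimum at $s = b$. Its logarithmic derivative there is $1 - 1/b$. Hence $b = 1$, which proves (1).

For (3), use (2) to choose $\delta_1,\ldots,\delta_e \in \Der(G)_{-1}$ and $w_1,\ldots,w_e \in G_1$ with $\delta_i w_i = 1$ and $\delta_i w_j = 0$ for $i \neq j$. The $\delta_i$ commute since $\Der(G)_{-2} = 0$. Now apply the slice theorem $e$ times.
\end{proof}

\subsection{The scheme of truncated ideal sequences} \label{sec:H}

Let $w_1,\ldots,w_k \in \fa_1$ lift a basis of $G_1$; we allow $k = 0$. Extend them to a list $z_1,\ldots,z_N \in \mathfrak{m}_x$ whose initial forms generate $G$, and put $a_i = v(z_i)$. Give $P = \CC[t_1,\ldots,t_N]$ the grading with $\deg t_i = a_i$, so that we have a graded surjection $P \to G$. Let $P_{\geq \lambda}$ be the span of the monomials of degree at least $\lambda$.

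The set $\Lambda$ of positive values of $v$ on $R$ is the semigroup generated by the $a_i$, so it is discrete. Fix $M \in \Lambda$ such that $a_i \leq M$ for all $i$, and $\ker(P \to G)$ is generated in degrees at most $M$. Recall that $\fa_{\mu} \subseteq \fa_M^2$ for $\mu \gg 0$. By repeatedly subtracting initial forms, we get
\begin{equation} \label{eq:approx}
\fa_{\lambda} \subseteq \{F(z) : F \in P_{\geq \lambda}\} + \fa_M^2 \quad \text{for all } \lambda \geq 0.
\end{equation}

\begin{defn}
Let $\Lambda_M = \Lambda \cap (0,M]$ and $\ell_{\lambda} = \dim R/\fa_{\lambda}$. We define
\[
H \subseteq \prod_{\lambda \in \Lambda_M} \mathrm{Hilb}^{\ell_{\lambda}}(X)
\]
to be the closed subscheme parametrizing the tuples of ideals $(\fb_{\lambda})$ such that
\[
\fb_{\mu} \subseteq \fb_{\lambda} \quad \text{for } \lambda \leq \mu, \qquad \fb_{\lambda}\fb_{\mu} \subseteq \fb_{\min(\lambda+\mu,M)} \quad \text{for all } \lambda, \mu.
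\]
Let $h \in H$ be the point $(\fa_{\lambda})$. For $\lambda_1 = \min \Lambda$ we have $\fa_{\lambda_1} = \mathfrak{m}_x$. So the corresponding projection is a morphism $\sigma \colon H \to \mathrm{Hilb}^1(X) = X$ with $\sigma(h) = x$.
\end{defn}

\begin{lem} \label{lem:tangent}
Let $w = (w_1,\ldots,w_k) \colon X \to \mathbb{A}^k$. Then the differential of $w \circ \sigma$ is injective on $T_hH$, and
\[
\dim T_hH \leq \dim \Der(G)_{-1}.
\]
\end{lem}

\begin{proof}
A tangent vector $\phi \in T_hH$ is given by $R$-linear maps $\phi_{\lambda} \colon \fa_{\lambda} \to R/\fa_{\lambda}$. The corresponding ideals of $R[\epsilon]/(\epsilon^2)$ are
\[
\fb_{\lambda} = \{f + \epsilon g : f \in \fa_{\lambda},\ g \equiv \phi_{\lambda}(f) \bmod \fa_{\lambda}\}.
\]
By linearity, $\phi_{\lambda}$ vanishes on $\fa_{\lambda}^2 \supseteq \fa_M^2$.

We first represent $\phi$ by a derivation $\xi = \sum_i \xi_i\,\partial/\partial t_i$ of $P$. If $\phi_{a_i}(z_i) = 0$, set $\xi_i = 0$. Otherwise, lift $\phi_{a_i}(z_i)$ to $g_i \in R$, so that $v(g_i) < a_i$. Using \eqref{eq:approx}, choose $\xi_i \in P_{\geq v(g_i)}$ with $\xi_i(z) \equiv g_i \bmod \fa_M^2$. The component of $\xi_i$ of degree $v(g_i)$ has non-zero image in $G$, namely the initial form of $g_i$.

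In both cases $z_i + \epsilon\xi_i(z) \in \fb_{a_i}$. For $\lambda \in \Lambda_M$ and $F \in P_{\geq \lambda}$, the equations of $H$ then give
\[
F(z) + \epsilon(\xi F)(z) = F(z_1 + \epsilon\xi_1(z),\ldots,z_N + \epsilon\xi_N(z)) \in \fb_{\lambda}.
\]
That is,
\begin{equation} \label{eq:phi}
\phi_{\lambda}(F(z)) = (\xi F)(z) \bmod \fa_{\lambda}.
\end{equation}

Assume $\phi \neq 0$. Then $\xi \neq 0$ by \eqref{eq:approx} and \eqref{eq:phi}. Let
\[
b = \max\{a_i - v(g_i) : \xi_i \neq 0\} > 0.
\]
The lowest homogeneous component $\xi^0$ of $\xi$ has degree $-b$. We claim that it preserves $\ker(P \to G)$.

Let $f$ be a homogeneous generator of this kernel, of degree $d \in \Lambda_M$. Then $f(z) \in \fa_{>d}$. By \eqref{eq:approx}, we can add terms of degree greater than $d$ to $f$ to get a polynomial $F$ with $F(z) \in \fa_M^2$. Thus $\phi_d(F(z)) = 0$, and \eqref{eq:phi} gives
\[
(\xi F)(z) \in \fa_d \subseteq \fa_{>d-b}.
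\]
On the other hand, $\xi F$ is the sum of $\xi^0f$, which has degree $d-b$, and terms of higher degree. Hence $\xi^0f$ maps to zero in $G$, as claimed.

So $\xi^0$ descends to a derivation $\delta \in \Der(G)_{-b}$. It is non-zero by the choice of the $\xi_i$. By Lemma \ref{lem:der}, we have $b = 1$ and $\delta|_{G_1} \neq 0$.

Let $\eta = d\sigma(\phi) \in T_xX$. Since $z_i + \epsilon\xi_i(z) \in \fb_{\lambda_1}$, we have $\eta(z_i) = -\xi_i(0)$. When $a_i = 1$, the constant $\xi_i(0)$ is the value of $\delta$ on the initial form of $z_i$. Identify $T_0\mathbb{A}^k$ with $G_1^{*}$ using the basis given by the $w_i$. We have shown that
\[
d(w \circ \sigma)(\phi) = -\delta|_{G_1} \neq 0.
\]
Thus $d(w \circ \sigma)$ is injective, and its image lies in the image of $\Der(G)_{-1} \to G_1^{*}$.
\end{proof}

\section{Loci of constant local volume}

\begin{lem} \label{lem:constructible}
Let $\pi \colon \mathcal{X} \to B$ be a family of klt varieties. Then the function $x \mapsto \hvol(x,\mathcal{X}_{\pi(x)})$ on $\mathcal{X}$ has finitely many level sets, and they are locally closed. On each level set, the Hilbert function of $G_x$, computed in the fiber through $x$, is locally constant. In particular, $x \mapsto \dim G_{x,1}$ is constructible on $\mathcal{X}$.
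\end{lem}

\begin{proof}
We may assume that $\mathcal{X}$ and $B$ are affine. Note that $\mathcal{X}$ is normal. The first assertion follows from Theorem \ref{thm:family}(1), applied to $\mathcal{X} \times_B \mathcal{X} \to \mathcal{X}$ with the diagonal section.

Let $S$ be a level set, and $T \to S$ be its normalization. The family $\mathcal{X} \times_B T \to T$ has constant local volume along the tautological section. By Theorem \ref{thm:family}(2), the colength of $\fa_{\lambda}(v_x)$ is constant on each connected component of $T$, for every $\lambda$. Hence it is constant on each irreducible component of $S$, and so on each connected component.
\end{proof}

\begin{thm} \label{thm:splitting}
Let $X$ be a klt variety, and $S$ be the level set of the local volume through $x \in X$, with its reduced structure. Let $w_1,\ldots,w_k$ lift a basis of $G_{x,1}$, and put $e = \dim T_xS$. Then the following hold:
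\begin{enumerate}[label=\emph{(\arabic*)},nosep]
\item The map $(w_1,\ldots,w_k)$ has injective differential on $T_xS$. In particular, $\dim_x S \leq e \leq k$, and $S$ is smooth at $x$ if $\dim_x S = k$.
\item $\Spec G_x \simeq \mathbb{A}^e \times X'$ compatibly with the grading, where the coordinates of $\mathbb{A}^e$ have degree one.
\end{enumerate}
\end{thm}

\begin{proof}
We may assume that $X$ is affine, and use the notation of Section \ref{sec:H}. Let $\nu \colon T \to S$ be the normalization. Apply Theorem \ref{thm:family}(2) to $X \times T \to T$, with the graph of $\nu$ as the section. The resulting ideals define a morphism $\tau \colon T \to H$ with $\sigma \circ \tau = \nu$, and $\tau$ sends every point of $\nu^{-1}(x)$ to $h$. So we have homomorphisms
\[
\widehat{\OO}_{X,x} \xrightarrow{\ \sigma^{*}\ } \widehat{\OO}_{H,h} \xrightarrow{\ \tau^{*}\ } \prod_{t \in \nu^{-1}(x)} \widehat{\OO}_{T,t}.
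\]
Since $\OO_S \to \nu_{*}\OO_T$ is injective and finite, the kernel of the composition is the ideal of $S$. By Lemma \ref{lem:tangent}, $d\sigma$ is injective at $h$, so $\sigma^{*}$ is surjective. Therefore $\widehat{\OO}_{S,x}$ is a quotient of $\widehat{\OO}_{H,h}$, and
\[
T_xS \subseteq d\sigma(T_hH).
\]
Now (1) follows from Lemma \ref{lem:tangent}. The same lemma gives $e \leq \dim \Der(G_x)_{-1}$, so (2) follows from Lemma \ref{lem:der}(3).
\end{proof}

\begin{exmp}
The level sets can have arbitrary singularities, and the bound $e \leq k$ is sharp. Let $W \subsetneq \mathbb{A}^k$ be a reduced closed subscheme, and $g$ be a general linear combination of generators of $I_W^5$. The hypersurface
\[
X = \{z_1^2 + z_2^2 + z_3^2 = g(w)\} \subset \mathbb{A}^3 \times \mathbb{A}^k
\]
is klt, and its singular locus is $\{0\} \times W$ by Bertini's theorem. At a singular point, give the $z_i$ weight $2$, and the centered coordinates of $\mathbb{A}^k$ weight $1$. This degenerates $X$ to the flat cone $(\CC^2/{\pm1}) \times \CC^k$, so it defines the minimizer by Theorem \ref{thm:sdc}. Hence $\{0\} \times W$ is a level set of the local volume, along which $\dim G_{x,1} = k$.
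\end{exmp}

\section{The metric stratification}

In this section, $Z$ is a K\"ahler--Einstein limit of type $(n,D)$.

\subsection{Algebraicity of the strata}

\begin{thm} \label{thm:algebraic}
The variety $Z$ is a finite disjoint union of smooth, irreducible, locally closed subvarieties $Z_{\alpha}$ such that $\theta$ and $\spl$ are constant on each $Z_{\alpha}$, and $\dim Z_{\alpha} \leq \spl|_{Z_{\alpha}}$. Hence $\cS^{2k}$ is constructible of dimension at most $k$.

Moreover, the sum of the degrees $(L^{\dim V} \cdot V)$ over the irreducible components $V$ of the closure of $\cS^{2k}$ is bounded in terms of $(n,D)$.
\end{thm}

\begin{proof}
By Theorem \ref{thm:cone}(2), the level sets of $\theta$ are those of the local volume. Partition them into smooth, irreducible, locally closed subvarieties $Z_{\alpha}$. Then $\spl$ is constant on $Z_{\alpha}$ by Lemma \ref{lem:constructible}, and is at least $\dim Z_{\alpha}$ by Theorem \ref{thm:splitting}(1). By Lemma \ref{lem:flat}, $\cS^{2k}$ is the union of those $Z_{\alpha}$ on which $\spl \leq k$.

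For the last assertion, note that $\theta$ is bounded below in terms of $(n,D)$. So there is $m = m(n,D)$ such that $mK_Z$ is Cartier, by \cite[Cor.\ 1.4]{XZ21}. By Theorem \ref{thm:DS}, the limits of type $(n,D)$ form a subset of a Hilbert scheme of finite type. Let $B$ be an irreducible component of the closure of this subset.

After shrinking $B$, we may assume that it is smooth, that the universal family $\mathcal{X} \to B$ has normal fibers, and that $\omega_{\mathcal{X}/B}^{[m]}$ is flat over $B$ and commutes with base change. A dense set of fibers is klt with $mK$ Cartier. So after shrinking again, $\mathcal{X} \to B$ is a family of klt varieties. By Noetherian induction, all limits of type $(n,D)$, with their embeddings, occur in finitely many such families.

In each family, $\{x \in \mathcal{X} : \dim G_{x,1} \leq k\}$ is a finite union of locally closed sets $W_i$, by Lemma \ref{lem:constructible}. If $Z = \mathcal{X}_b$, then every component of the closure of $\cS^{2k}$ is a component of some $(\overline{W_i})_b$. The number and the degrees of these components are bounded independently of $b$.
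\end{proof}

\subsection{Volume estimates}

We bound the size of a subvariety by giving a lower bound for its volume in each ball centered on it. For divisors, this approach is used in \cite{CDS15}.

\begin{lem} \label{lem:uniform}
There is $\delta = \delta(n,D) > 0$ with the following property. For every $x \in Z$ and $0 < r \leq 1$, there are $\rho \in [\delta r, r]$, a function $\varphi$ on $B(x,\rho)$, and a holomorphic map $F \colon B(x,\rho) \to \CC^N$, such that:
\begin{enumerate}[label=\emph{(\arabic*)},nosep]
\item $\omega = \ddb\varphi$, $|\varphi| \leq r^2/\delta$, and $\varphi$ is locally $(r/\delta)$-Lipschitz;
\item $F(x) = 0$, $F$ is locally $1$-Lipschitz, and $|F(y)| \geq \delta r$ whenever $d(x,y) = 2\rho/3$.
\end{enumerate}
\end{lem}

\begin{proof}
We first prove the statement with $r = 1$ for all pointed manifolds in $\mathcal{K}(n,\kappa)$. Here we also require that $N \leq 1/\delta$, and that $|F| \geq \delta$ on the whole annulus $\rho/2 \leq d(x,\cdot) \leq 3\rho/4$.

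Suppose this fails for $(M_i,x_i)$ and $\delta = 1/i$. Pass to a convergent subsequence and apply Theorem \ref{thm:charts}, where we may take $\rho \leq 1$. Put
\[
\varphi_i = -\frac{1}{m}\log|s_{i,0}|^2, \qquad F_i = \epsilon\left(\frac{s_{i,j}}{s_{i,0}} - \frac{s_{i,j}}{s_{i,0}}(x_i)\right)_{j=1}^N,
\]
with $\epsilon > 0$ small and fixed. The $\varphi_i$ are potentials, with uniformly bounded values and gradients, and $|\nabla F_i| \leq 1$. The limit of the $F_i$ is injective, so $|F_i|$ is bounded below on the annulus for $i \gg 0$. This is a contradiction.

Now let $x \in Z$ and $0 < r \leq 1$. Choose an integer $a$ with $r/2 \leq a^{-1/2} \leq r$. Apply the statement just proved to $(M_i,L_i^a,a\omega_i)$, where $(M_i,x_i) \to (Z,x)$, and pass to the limit by the Arzel\`a--Ascoli theorem. On the smooth locus, the limit function is a potential and the limit map is holomorphic. The map is then holomorphic everywhere by normality. It remains to scale back and replace $\delta$ with $\delta/2$.
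\end{proof}

\begin{lem} \label{lem:lelong}
Let $V \subseteq Z$ be an irreducible closed subvariety of dimension $d$. For $0 < r \leq 1$, it can be covered by at most $C(n,D)(L^d \cdot V)r^{-2d}$ balls of radius $2r$. In particular, $\cH^{2d}(V) < \infty$.
\end{lem}

\begin{proof}
Let $x \in V$, and take $\rho, \varphi, F$ as in Lemma \ref{lem:uniform}. Put
\[
\Omega = \{y \in B(x,2\rho/3) : |F(y)| < \delta r\}.
\]
Then $F$ is a proper map from $\Omega$ to the ball of radius $\delta r$ in $\CC^N$. Since $L$ is ample and $\omega$ has a potential on $\Omega$, there is no compact curve in $\Omega$. So this map is finite, and $F(V \cap \Omega)$ is a $d$-dimensional analytic subset of the ball passing through its center.

Let $\omega_0$ be the Euclidean K\"ahler form. Since $F$ is locally $1$-Lipschitz, $\varphi - |F|^2/2$ is plurisubharmonic on the smooth locus of $\Omega$, hence also on $V \cap \Omega$. By Lelong's inequality,
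\[
\mu_V(B(x,r)) \geq \frac{1}{d!}\int_{V \cap \Omega} (F^{*}\omega_0)^d \geq \beta_{2d}(\delta r)^{2d}.
\]
Take a maximal set of points of $V$ with pairwise distances at least $2r$. The balls of radius $2r$ around them cover $V$. The balls of radius $r$ around them are disjoint, so their number is bounded as claimed by \eqref{eq:mass}.
\end{proof}

\begin{thm} \label{thm:minkowski}
We have $\Vol B_r(\cS^{2k}) \leq C(n,D)r^{2n-2k}$ for all $0 < r \leq 1$.
\end{thm}

\begin{proof}
By Theorem \ref{thm:algebraic} and Lemma \ref{lem:lelong}, $B_r(\cS^{2k})$ is covered by at most $C(n,D)r^{-2k}$ balls of radius $3r$. Each of them has volume at most $C(n)r^{2n}$ by volume comparison.
\end{proof}

\subsection{Hausdorff measures of the strata}

We normalize $\cH^s$ so that it is the Lebesgue measure on $\RR^s$.

\begin{lem} \label{lem:density}
Let $U = Z_{\alpha}$ be one of the subvarieties in Theorem \ref{thm:algebraic}, with $\dim U = \spl|_U = k \geq 1$. Let $\mu = \mu_{\overline{U}}|_U$, $x \in U$, and $r_j \to 0$. Then the following hold:
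\begin{enumerate}[label=\emph{(\arabic*)},nosep]
\item $r_j^{-2k}\mu(\overline{B}(x,r_j)) \to \beta_{2k}$.
\item If $E_j \subseteq U$ are closed sets with $x \in E_j$ and $\diam E_j \leq r_j$, then
\[
\limsup_{j \to \infty} r_j^{-2k}\mu(E_j) \leq 2^{-2k}\beta_{2k}.
\]
\end{enumerate}
\end{lem}

\begin{proof}
It suffices to prove both statements along a subsequence of an arbitrary sequence. Write $d_j = r_j^{-1}d$, and let $B_j(s)$ be the $d_j$-ball of radius $s$ around $x$. The spaces $(Z,d_j,x)$ converge to $C_x = \CC^k \times C'$.

Let $w = (w_1,\ldots,w_k)$ lift a basis of $G_{x,1}$. By Theorem \ref{thm:splitting}(1), $w|_U$ is biholomorphic near $x$. Apply Theorem \ref{thm:cone}(4) to the span of the $w_i$, at the scales $8r_j$. Together with Lemma \ref{lem:flat}, it gives matrices $A_j \in \mathrm{GL}_k(\CC)$ such that $u_j = A_jw$ converges uniformly on $B_j(4)$ to the projection $u \colon C_x \to \CC^k$.

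By Lemma \ref{lem:spine}, all limit points of the sets $U \cap B_j(4)$ lie on $\CC^k \times \{o\}$. Hence
\begin{equation} \label{eq:isom}
|u_j(y) - u_j(y')| - d_j(y,y') \to 0 \quad \text{uniformly for } y, y' \in U \cap B_j(4).
\end{equation}
Let $\mathbb{B} \subset \CC^k$ be the open ball of radius $2$, and $U_j = U \cap B_j(3) \cap u_j^{-1}(\mathbb{B})$. For $j \gg 0$, the set $U$ is closed in $B_j(4)$, so $u_j \colon U_j \to \mathbb{B}$ is proper by \eqref{eq:isom}. It is also injective, because $w|_U$ is injective near $x$. So it is biholomorphic.

Apply Lemma \ref{lem:uniform} with $r = 16r_j/\delta$. We get potentials $\varphi_j$ for $r_j^{-2}\omega$ that are uniformly bounded and uniformly Lipschitz on $B_j(4)$. After passing to a subsequence, they converge uniformly to a continuous function $\varphi$. On the regular locus of $C_x$, both $\varphi$ and $\varrho^2/2$ are potentials for the cone metric, where $\varrho$ is the distance to the vertex. Thus $\varphi - \varrho^2/2$ is pluriharmonic on the slices $\CC^k \times \{c\}$ for regular points $c \in C'$. By continuity, it is pluriharmonic on $\CC^k \times \{o\}$ as well.

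Therefore the plurisubharmonic functions $\varphi_j \circ (u_j|_{U_j})^{-1}$ converge uniformly on $\mathbb{B}$ to the sum of $|u|^2/2$ and a pluriharmonic function. The Monge--Amp\`ere operator is continuous under uniform convergence. So the measures
\[
\nu_j = (u_j)_{*}\bigl(r_j^{-2k}\mu|_{U_j}\bigr)
\]
converge weakly on $\mathbb{B}$ to the Lebesgue measure. Together with \eqref{eq:isom}, this proves (1).

For (2), we may assume that the compact sets $u_j(E_j)$ converge in the Hausdorff distance to a compact set $K \subset \mathbb{B}$. By \eqref{eq:isom}, $\diam K \leq 1$. Then $\limsup \nu_j(u_j(E_j))$ is at most the Lebesgue measure of $K$, which is at most $2^{-2k}\beta_{2k}$ by the isodiametric inequality.
\end{proof}

\begin{thm} \label{thm:measure}
Let $V_1,\ldots,V_m$ be the $k$-dimensional components of the closure of $\cS^{2k}$. Then
\[
\cH^{2k}(\cS^{2k}) = \frac{(2\pi)^k}{k!}\sum_{i=1}^m (L^k \cdot V_i).
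\]
\end{thm}

\begin{proof}
For $k = 0$, both sides count the points of $\cS^0$. Assume $k \geq 1$, and let $Z_{\alpha} \subseteq \cS^{2k}$. If $\dim Z_{\alpha} < k$, then $\cH^{2k}(Z_{\alpha}) = 0$ by Lemma \ref{lem:lelong}. If $\dim Z_{\alpha} = k$, then $\spl = k$ on $Z_{\alpha}$. In this case Lemmas \ref{lem:density} and \ref{lem:criterion} give
\[
\cH^{2k}(Z_{\alpha}) = \mu_{\overline{Z_{\alpha}}}(Z_{\alpha}) = \frac{(2\pi)^k}{k!}(L^k \cdot \overline{Z_{\alpha}}),
\]
where the second equality follows from \eqref{eq:mass}. Each $V_i$ is the closure of exactly one such $Z_{\alpha}$.
\end{proof}

\subsection{Example: Strata that are not locally closed} \label{sec:example}

Consider an affine chart of $\mathbb{P}^5$ with coordinates $z_1,z_2,z_3,w_1,w_2$ and origin $p$. Let $\ell \subset \mathbb{P}^5$ be the line $z_1 = z_2 = z_3 = w_1 = 0$. Give the $z_i$ weight $2$ and the $w_i$ weight $1$. Let $\mathfrak{c}$ be the ideal generated by the monomials of weight at least $5$, and $q = z_1^2 + z_2^2 + z_3^2$. The ideal $(q) + \mathfrak{c}$ is cosupported at $p$, so
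\[
\mathscr{J} = \mathscr{I}_{\ell}^2 \cap \bigl((q) + \mathfrak{c}\bigr)
\]
is an ideal sheaf on $\mathbb{P}^5$. Let $Z$ be the zero locus of a general section of $\mathscr{J}(d)$ for $d \gg 0$.

By Bertini's theorem, $Z$ is smooth away from $\ell$. Along $\ell \smallsetminus \{p\}$, the quadratic part of its equation is a general family of quadratic forms in four variables. So it has rank at least $3$ everywhere, and rank $4$ on a dense open subset $\ell^{\circ}$. At $p$, the equation is a non-zero multiple of $q$ plus terms of weight at least $5$. Thus every singular point of $Z$ is a double point of rank at least $3$, and $Z$ has canonical singularities.

The divisor $K_Z$ is ample, and $Z$ is a limit of smooth hypersurfaces. By \cite{Son17}, their K\"ahler--Einstein metrics converge in the Gromov--Hausdorff sense to the compact space $Z$. Hence $Z$ is a K\"ahler--Einstein limit.

\begin{lem}
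We have $\spl = 1$ on $\ell^{\circ}$, and $\spl(p) = 2$. In particular, $\cS^2 \subset Z$ is not closed.
\end{lem}

\begin{proof}
At $p$, the weights above degenerate $Z$ to the flat cone $(\CC^2/{\pm1}) \times \CC^2$. At a point of $\ell^{\circ}$, give weight $3/2$ to four coordinates defining $\ell$, and weight $1$ to a coordinate along $\ell$. This degenerates $Z$ to the product of $\CC$ with the three-dimensional quadric cone, with the grading of its Ricci-flat cone metric.

Both valuations have log discrepancy $4$, and they are the minimizers by Theorem \ref{thm:sdc}. The degree one parts of their graded algebras have dimensions $2$ and $1$, respectively.
\end{proof}

Now let $Z' \subset \mathbb{P}^3$ be a quintic surface whose only singularity is a node $p'$. It is a K\"ahler--Einstein limit for the same reason, and so is $Z \times Z'$. The function $\spl$ is additive on products. Hence the stratum $\cS^6$ of $Z \times Z'$ contains $\ell^{\circ} \times Z'$, and its closure contains $\{p\} \times Z'$. But $\spl(p,y) = 4$ for $y \neq p'$, while $\spl(p,p') = 2$. So $\cS^6$ meets $\{p\} \times Z'$ in a single point. It is not open in its closure, that is, it is not locally closed.

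\appendix

\section{A density criterion for Hausdorff measures}

We include the proof of the following standard fact; cf.\ \cite[\S2.10]{Fed69}.

\begin{lem} \label{lem:criterion}
Let $U$ be a separable metric space, $\mu$ be a finite Borel measure on $U$, and $s \geq 1$ be an integer. Suppose that for every $x \in U$ and $\epsilon > 0$ there is $r_0 > 0$ such that:
\begin{enumerate}[label=\emph{(\arabic*)},nosep]
\item $\beta_sr^s \leq (1+\epsilon)\mu(\overline{B}(x,r))$ for all $0 < r < r_0$;
\item $\mu(E) \leq (1+\epsilon)\beta_s(\diam E/2)^s$ for all closed sets $E \ni x$ with $\diam E < r_0$.
\end{enumerate}
Then $\cH^s(U) = \mu(U)$.
\end{lem}

\begin{proof}
Fix $\epsilon > 0$. Let $U_m$ be the set of points where (2) holds with $r_0 = 1/m$. Covering $U_m$ by closed sets of small diameter that meet it, we see that its outer $\mu$-measure is at most $(1+\epsilon)\cH^s(U)$. The sets $U_m$ increase to $U$, so $\mu(U) \leq (1+\epsilon)\cH^s(U)$.

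Conversely, fix $\eta > 0$. The closed balls of radius less than $\eta$ that satisfy (1) form a fine cover of $U$. By Vitali's covering lemma, there are countably many disjoint balls $\overline{B}(x_i,r_i)$ in this cover such that for every $m$,
\[
U \subseteq \bigcup_{i \leq m} \overline{B}(x_i,r_i) \cup \bigcup_{i > m} \overline{B}(x_i,5r_i).
\]
We have $\sum_i \beta_sr_i^s \leq (1+\epsilon)\mu(U) < \infty$. Letting $m \to \infty$ and then $\eta \to 0$, we get $\cH^s(U) \leq (1+\epsilon)\mu(U)$.
\end{proof}

\begin{thebibliography}{LWX21}

\bibitem[BT82]{BT82} E.~Bedford and B.~A.~Taylor, \emph{A new capacity for plurisubharmonic functions}, Acta Math. \textbf{149} (1982).

\bibitem[Blu18]{Blu18} H.~Blum, \emph{Existence of valuations with smallest normalized volume}, Compos. Math. \textbf{154} (2018).

\bibitem[BL21]{BL21} H.~Blum and Y.~Liu, \emph{The normalized volume of a singularity is lower semicontinuous}, J. Eur. Math. Soc. \textbf{23} (2021).

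\bibitem[CC96]{CC96} J.~Cheeger and T.~H.~Colding, \emph{Lower bounds on Ricci curvature and the almost rigidity of warped products}, Ann. of Math. \textbf{144} (1996).

\bibitem[CC97]{CC97} J.~Cheeger and T.~H.~Colding, \emph{On the structure of spaces with Ricci curvature bounded below. I}, J. Differential Geom. \textbf{46} (1997).

\bibitem[CCT02]{CCT02} J.~Cheeger, T.~H.~Colding and G.~Tian, \emph{On the singularities of spaces with bounded Ricci curvature}, Geom. Funct. Anal. \textbf{12} (2002).

\bibitem[CJN21]{CJN21} J.~Cheeger, W.~Jiang and A.~Naber, \emph{Rectifiability of singular sets of noncollapsed limit spaces with Ricci curvature bounded below}, Ann. of Math. \textbf{193} (2021).

\bibitem[CN13]{CN13} J.~Cheeger and A.~Naber, \emph{Lower bounds on Ricci curvature and quantitative behavior of singular sets}, Invent. Math. \textbf{191} (2013).

\bibitem[CN15]{CN15} J.~Cheeger and A.~Naber, \emph{Regularity of Einstein manifolds and the codimension 4 conjecture}, Ann. of Math. \textbf{182} (2015).

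\bibitem[CDS15]{CDS15} X.~Chen, S.~Donaldson and S.~Sun, \emph{K\"ahler--Einstein metrics on Fano manifolds, I--III}, J. Amer. Math. Soc. \textbf{28} (2015).

\bibitem[Che24]{Che24} Z.~Chen, \emph{Stable degeneration of families of klt singularities with constant local volume}, arXiv preprint (2024).

\bibitem[Dem85]{Dem85} J.-P.~Demailly, \emph{Mesures de Monge--Amp\`ere et caract\'erisation g\'eom\'etrique des vari\'et\'es alg\'ebriques affines}, M\'em. Soc. Math. France \textbf{19} (1985).

\bibitem[DS14]{DS14} S.~Donaldson and S.~Sun, \emph{Gromov--Hausdorff limits of K\"ahler manifolds and algebraic geometry}, Acta Math. \textbf{213} (2014).

\bibitem[DS17]{DS17} S.~Donaldson and S.~Sun, \emph{Gromov--Hausdorff limits of K\"ahler manifolds and algebraic geometry, II}, J. Differential Geom. \textbf{107} (2017).

\bibitem[Fed69]{Fed69} H.~Federer, \emph{Geometric measure theory}, Springer, 1969.

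\bibitem[Gir74]{Gir74} J.~Giraud, \emph{Sur la th\'eorie du contact maximal}, Math. Z. \textbf{137} (1974).

\bibitem[HS17]{HS17} H.-J.~Hein and S.~Sun, \emph{Calabi--Yau manifolds with isolated conical singularities}, Publ. Math. IH\'ES \textbf{126} (2017).

\bibitem[Hir64]{Hir64} H.~Hironaka, \emph{Resolution of singularities of an algebraic variety over a field of characteristic zero, I, II}, Ann. of Math. \textbf{79} (1964).

\bibitem[JN21]{JN21} W.~Jiang and A.~Naber, \emph{$L^2$ curvature bounds on manifolds with bounded Ricci curvature}, Ann. of Math. \textbf{193} (2021).

\bibitem[Ket15a]{Ket15a} C.~Ketterer, \emph{Cones over metric measure spaces and the maximal diameter theorem}, J. Math. Pures Appl. \textbf{103} (2015).

\bibitem[Ket15b]{Ket15b} C.~Ketterer, \emph{Obata's rigidity theorem for metric measure spaces}, Anal. Geom. Metr. Spaces \textbf{3} (2015).

\bibitem[Li18]{Li18} C.~Li, \emph{Minimizing normalized volumes of valuations}, Math. Z. \textbf{289} (2018).

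\bibitem[LWX21]{LWX21} C.~Li, X.~Wang and C.~Xu, \emph{Algebraicity of the metric tangent cones and equivariant K-stability}, J. Amer. Math. Soc. \textbf{34} (2021).

\bibitem[LX18]{LX18} C.~Li and C.~Xu, \emph{Stability of valuations: higher rational rank}, Peking Math. J. \textbf{1} (2018).

\bibitem[LN20]{LN20} N.~Li and A.~Naber, \emph{Quantitative estimates on the singular sets of Alexandrov spaces}, Peking Math. J. \textbf{3} (2020).

\bibitem[LS22]{LS22} G.~Liu and G.~Sz\'ekelyhidi, \emph{Gromov--Hausdorff limits of K\"ahler manifolds with Ricci curvature bounded below}, Geom. Funct. Anal. \textbf{32} (2022).

\bibitem[Nab20]{Nab20} A.~Naber, \emph{Conjectures and open questions on the structure and regularity of spaces with lower Ricci curvature bounds}, SIGMA \textbf{16} (2020).

\bibitem[Son17]{Son17} J.~Song, \emph{Degeneration of K\"ahler--Einstein manifolds of negative scalar curvature}, arXiv preprint (2017).

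\bibitem[Xu20]{Xu20} C.~Xu, \emph{A minimizing valuation is quasi-monomial}, Ann. of Math. \textbf{191} (2020).

\bibitem[XZ21]{XZ21} C.~Xu and Z.~Zhuang, \emph{Uniqueness of the minimizer of the normalized volume function}, Camb. J. Math. \textbf{9} (2021).

\bibitem[XZ25]{XZ25} C.~Xu and Z.~Zhuang, \emph{Stable degenerations of singularities}, J. Amer. Math. Soc. \textbf{38} (2025).

\end{thebibliography}

\end{document}
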